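\documentclass[reqno,a4paper]{amsart}

\usepackage{enumerate}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{structhm}{Structure Theorem}
\newtheorem*{exthm}{Existence Theorem}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\OO}{{\mathcal O}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\QQ}{{\mathcal Q}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\T}{{\mathcal T}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\pp}{{\mathbb P}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
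\DeclareMathOperator{\PGL}{PGL}

\title{Numerical Campedelli surfaces and nets of cubic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A \emph{numerical Campedelli surface} is a minimal surface of general type
with $p_g=0$ and $K^2=2$. The known algebraic descriptions of these surfaces
require a large fundamental group or an automorphism.

We prove a structure theorem which requires neither. Numerical Campedelli
surfaces with base point free bicanonical system correspond bijectively to the
nets of cubic forms in seven variables, up to a change of variables, whose
general member is a sum of eight cubes and which satisfy two open conditions.
The surface is the variety of the summands. For every abelian group of order
at most $7$, the trivial one included, we show that the theorem describes the
general member of a whole component of the moduli space with that fundamental
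group.
\end{abstract}

\maketitle

\section{Introduction.}

Surfaces of general type with $p_g=0$ entered algebraic geometry in the early
1930s, with an example of Godeaux having $K^2=1$ and one of Campedelli having
$K^2=2$. The minimal surfaces with these invariants are now named
\emph{numerical Godeaux} and \emph{numerical Campedelli surfaces}. Since they
have no canonical curve, they are hard to describe by equations, and for a
long time there were essentially two ways of doing so.

The first is to pass to an \'etale cover, where canonical curves appear. This
is how Miyaoka and Reid described the numerical Godeaux surfaces with torsion
of order at least $3$ (see \cite{miyaoka, reid}), and how Dias and Rito treated
torsion of order $2$ in \cite{DR}. The second is to pass to a quotient.
Calabri, Ciliberto and Mendes Lopes classified in \cite{CCM} the numerical
Godeaux surfaces with an involution, whatever their torsion, by showing that
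the bicanonical map factors through the involution. Neither method says
anything about a simply connected surface without automorphisms. For $K^2=1$
this gap was addressed by Schreyer and Stenger \cite{SS}, who built a complete
family of simply connected surfaces out of the lines on an intersection of four
quadrics in $\pp^{11}$.

For $K^2=2$ the same two methods have been used. The algebraic fundamental
group has order at most $9$, and the surfaces for which the order is $8$ or $9$
are classified in \cite{MPR, MP}. Involutions are studied in \cite{CMP}, and
many further examples are listed in \cite{BCP}. Simply connected numerical
Campedelli surfaces were found by Lee and Park \cite{LP} by smoothing singular
rational surfaces, a procedure which gives no equations. Special ones arise as
double covers of singular Godeaux surfaces (see \cite{PSU, Sz}). We know of no
algebraic description of a complete family of them, nor of any structure
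theorem for $K^2=2$ which is independent of the torsion.

The purpose of this paper is to give such a theorem. As in \cite{CCM}, we start
from the bicanonical map, which now has degree $8$ onto the plane when it is a
morphism. We show that all of its fibres are recorded by three cubic forms.

A \emph{net} is a $3$-dimensional vector space of forms. We say that a net $N$
of cubic forms in seven variables is a \emph{Sylvester net} if:
\begin{itemize}
\item[$\bullet$] its general member is a sum $\ell_1^3+\dots+\ell_8^3$ of eight
cubes of linear forms;
\item[$\bullet$] the apolar ideal of each non-zero member is generated by
quadrics.
\end{itemize}
The second condition is open. It says that no member is a cone and that each
member is determined, up to a scalar, by the span of its partial derivatives.
As in Sylvester's pentahedral theorem, the eight summands are then unique, and
we let
\[
X_N\subset\pp^2\times\pp^6
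\]
be the closure of the set of pairs $([f],[\ell])$ such that $f\in N$ is a sum
of eight cubes and $\ell^3$ is one of them.

\begin{structhm}
\hfill
\begin{enumerate}
\item For every Sylvester net $N$, the surface $X_N$ is connected and
Gorenstein, with ample canonical class, $K^2=2$ and $p_g=q=0$. Its projections
to $\pp^2$ and to $\pp^6$ are its bicanonical and its tricanonical map.
\item If $S$ is a numerical Campedelli surface and $|2K_S|$ has no base points,
then the canonical model of $S$ is isomorphic to $X_N$ for a Sylvester net $N$.
The net is unique up to a linear change of the seven variables, and $\Aut(S)$
is its stabilizer in $\PGL_7$.
\end{enumerate}
\end{structhm}

So the numerical Campedelli surfaces with free bicanonical system are exactly
the minimal resolutions of those $X_N$ which have at most Du Val singularities.
They are parametrized, modulo $\PGL_7$, by an open subset of the variety of
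planes contained in the eighth secant variety of the cubic Veronese embedding
of $\pp^6$ (see Corollary \ref{c:moduli}).

The hypothesis on $|2K_S|$ is open in moduli, but it can fail on an entire
component: this happens for torsion $\Z/9\Z$, by \cite{MP}. It is therefore
necessary to show that the theorem does reach surfaces with small fundamental
group.

\begin{exthm}
Let $G$ be an abelian group of order at most $7$, possibly trivial. The moduli
space of numerical Campedelli surfaces has an irreducible component of
dimension $6$ whose general member has topological fundamental group $G$ and is
a smooth surface of the form $X_N$.
\end{exthm}

The main point of this statement is that the surfaces have the form $X_N$. Its
proof does not use the known examples, and gives in particular a short
construction of simply connected numerical Campedelli surfaces, without
rational blow-downs.

The paper is arranged as follows. In section \ref{s:cubics} we study a single
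cubic form. If it is a limit of sums of eight cubes and its apolar ideal is
generated by quadrics, then the linear syzygies among these $21$ quadrics
involve only $20$ of them, and these cut out a scheme of length $8$. In section
\ref{s:nets} we let the form vary in a net. The remaining quadric gives a
relation between the two hyperplane classes of $X_N$, and a computation of
degrees determines this relation and the canonical class. The converse is
proved in section \ref{s:surfaces}, where the net is obtained from the trace
map of the bicanonical morphism. In section \ref{s:ex} we prove the Existence
Theorem by smoothing the union of two elliptic ruled surfaces which meet along
a curve of genus $2$.

Several of our tools come from earlier work. The embedding of the fibres of a
Gorenstein cover used in Lemma \ref{l:algebra} is that of Casnati and Ekedahl
\cite{CE}. For the use of syzygies of the apolar ideal in the study of sums of
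powers we refer to \cite{RS}, and for cubic forms attached to canonical curves
to \cite{IR}. Cubics in $n$ variables which are sums of $n+1$ cubes are studied
in \cite{CG}, and the meaning of a cubic generator of the apolar ideal is
explained in \cite{BBKT}. The ruled surfaces of section \ref{s:ex}, with their
curves of genus $2$, occur in \cite{FPR}, where a single one is glued to itself
to give stable Godeaux surfaces. Symplectic sums along curves of genus $2$ with
the same Chern numbers as ours are constructed in \cite{BK}, and smoothings of
normal crossing surfaces are applied to $p_g=0$ in \cite{So}.

Our results stop short of a complete classification. We do not count the
components of the variety of Sylvester nets, we do not treat surfaces whose
bicanonical system has base points, and we do not decide whether our simply
connected component is the one of Lee and Park.

\section{Notation and conventions.}

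We work over $\C$. For a projective Gorenstein surface $X$, possibly reducible,
$K_X$ is the class of the dualizing sheaf $\omega_X$, and we set
$p_g=h^2(X,\OO_X)$ and $q=h^1(X,\OO_X)$. Linear equivalence is denoted by
$\equiv$. We also fix:
\begin{tabbing}
\hspace{\parindent}\= $\pp(V)$:\quad \= explanation \kill
\> $V$: \> a vector space of dimension $7$; \\
\> $T$: \> the symmetric algebra of $V$, with graded pieces $T_d$; \\
\> $\pp(V)$: \> the space $\Proj T$, whose points are the classes $[\ell]$ of
non-zero $\ell\in V^*$.
\end{tabbing}

A \emph{cubic form} is a linear functional $f$ on $T_3$, or equivalently the
polynomial $v\mapsto f(v^3)$ on $V$. For $\ell\in V^*$, the form $\ell^3$ is
given by $\ell^3(v_1v_2v_3)=\ell(v_1)\ell(v_2)\ell(v_3)$. We denote by
$\sigma_8$ the closure of the set of sums of eight cubes in the projective
space of cubic forms. It is irreducible. The plane corresponding to a net $N$
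is denoted by $\Pi_N$.

The \emph{apolar ideal} $f^\perp\subset T$ of $f\ne0$ is defined by
\[
f^\perp_d=\{g\in T_d : f(gT_{3-d})=0\}\quad (d\le3),\qquad
f^\perp_d=T_d\quad (d\ge4).
\]
The ring $T/f^\perp$ is Artinian and Gorenstein, with socle in degree $3$. We
call $f$ \emph{admissible} if $f^\perp$ is generated by quadrics.

If $A$ is a finite dimensional commutative algebra, a functional generates the
$A$-module $A^*$ if and only if its kernel contains no non-zero ideal.

\section{Sums of eight cubes in seven variables.}\label{s:cubics}

\begin{lem}\label{l:open}
A non-zero cubic form $f$ is admissible if and only if $f^\perp_1=0$ and
$Vf^\perp_2=f^\perp_3$. In this case $T/f^\perp$ has Hilbert function
$1,7,7,1$. The admissible forms make up an open set $\Omega$ of the projective
space of cubic forms, over which the spaces $f^\perp_2$ form a vector bundle of
rank $21$.
\end{lem}

\begin{proof}
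The two conditions are clearly necessary. To see that they suffice, let $g$ be
a quartic form vanishing on $Vf_3^\perp$. All partial derivatives of $g$ are
multiples of $f$. If $g\neq0$, then $g$ and $f$ are powers of a linear form,
against $f_1^\perp=0$. Hence $Vf_3^\perp=T_4$.

The condition $f_1^\perp=0$ is open, and by duality it gives the Hilbert
function, so that $\dim f_2^\perp=28-7=21$. The second condition then says that
a map of vector bundles is surjective.
\end{proof}

The next lemma is the source of all the admissible forms we shall meet.

\begin{lem}\label{l:algebra}
Let $A$ be a commutative algebra of dimension $8$ and let $\lambda$ and $\tau$
each generate the $A$-module $A^*$. Identify $V$ with $\ker\lambda$ and set
$f(v_1v_2v_3)=\tau(v_1v_2v_3)$. Then:
\begin{enumerate}[\rm(i)]
\item $V$ defines a closed embedding $\Spec A\subset\pp(V)$, whose ideal $I$ is
generated by quadrics, is contained in $f^\perp$, and satisfies
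$\dim (T/I)_d=8$ for $d\ge2$;
\item $f$ is admissible.
\end{enumerate}
\end{lem}

\begin{proof}
The hyperplane $V$ is not an ideal, so it differs from each of the finitely
many maximal ideals of $A$, and it contains a unit $u$. Replacing $V$,
$\lambda$, $\tau$ by $u^{-1}V$, $u\lambda$, $u^3\tau$, we may assume that
$1\in V$.

The bilinear form $b(a,a')=\lambda(aa')$ is non-degenerate, and $V$ is the
orthogonal of $1$. The span $V\cdot V$ contains $V$. It is larger than $V$,
because a subspace of dimension $7$ cannot be isotropic. So $V\cdot V=A$, and
$V$ gives a closed embedding with homogeneous coordinate ring
\[
B=T/I=\C\oplus V\oplus A\oplus A\oplus\cdots .
\]
The element $t=1\in B_1$ is not a zero divisor, and
$B/tB=\C\oplus (V/\C t)\oplus (A/V)$. The multiplication of this ring is given
by the non-degenerate form which $b$ induces on $V/\C t$. In an orthonormal
basis $y_1,\dots,y_6$, its ideal is generated by the quadrics $y_iy_j$ and
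$y_i^2-y_j^2$, $i\ne j$. It follows that $I$ is generated by quadrics. The
inclusion $I\subset f^\perp$ is clear, and (i) is proved.

If $v\in f_1^\perp$, then $\tau(vA)=0$, so $v=0$. Let now $g$ be a cubic form
vanishing on $Vf_2^\perp$. By (i) it vanishes on $I_3$, so it is induced by
$a\tau$ for some $a\in A$. Write $\lambda=\varepsilon\tau$, with
$\varepsilon\in A=B_2$. A quadric lifting $\varepsilon$ belongs to $f^\perp_2$,
hence $0=\tau(a\varepsilon V)=b(a,V)$. Therefore $a$ is a scalar and $g$ is a
multiple of $f$. This shows that $Vf_2^\perp=f_3^\perp$, and (ii) follows from
Lemma \ref{l:open}.
\end{proof}

\begin{rem}\label{r:sums}
Let $f=\ell_1^3+\dots+\ell_8^3$, where the $\ell_i$ span $V^*$, and let
$\sum c_i\ell_i=0$ be their linear relation. If no $c_i$ vanishes, then $f$
arises from Lemma \ref{l:algebra}: take $A=\C^8$, $\lambda(a)=\sum c_ia_i$,
$\tau(a)=\sum a_i$, and embed $V$ by $v\mapsto(\ell_i(v))$. In particular the
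general point of $\sigma_8$ arises in this way.

So does every admissible sum of eight cubes. Indeed the $\ell_i$ span $V^*$
because $f^\perp_1=0$. If $c_1=0$, say, there is $v\in V$ with $\ell_1(v)=1$
and $\ell_i(v)=0$ for $i>1$. Then every quadric of $f^\perp$ vanishes at
$[\ell_1]$, which is impossible, as these quadrics generate an Artinian
quotient.
\end{rem}

We now recover the scheme $\Spec A$ from the form. For $f$ admissible, let
\[
Z_f=\ker(V\otimes f_2^\perp\to T_3)
\]
be the space of linear syzygies of $f^\perp$, and let $J_f$ be the smallest
subspace of $f_2^\perp$ such that $Z_f\subset V\otimes J_f$. In other words,
$J_f$ is the image of the contraction $V^*\otimes Z_f\to f_2^\perp$.

\begin{prop}\label{p:scheme}
Let $[f]\in\sigma_8\cap\Omega$, and set $B=T/(J_f)$ and $\Gamma_f=\Proj B$.
Then:
\begin{enumerate}[\rm(i)]
\item $J_f$ is a hyperplane of $f_2^\perp$, and $B$ has Hilbert function
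$1,7,8,8,8,\dots$;
\item a quadric $Q\in f_2^\perp\setminus J_f$ is not a zero divisor in $B$;
\item $\Gamma_f$ has length $8$, it does not meet $\{Q=0\}$, and
$B_d=H^0(\OO_{\Gamma_f}(d))$ for $d\ge2$;
\item the functional induced by $f$ on $H^0(\OO_{\Gamma_f}(3))$ vanishes on no
non-zero $\OO_{\Gamma_f}$-submodule;
\item if $f$ arises from Lemma \ref{l:algebra}, then $\Gamma_f=\Spec A$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the pairs $([f],J)$, with $[f]\in\Omega$ and $J$ a hyperplane of
$f_2^\perp$, such that
\begin{equation}\label{e:star}
\dim\bigl(T/(J)\bigr)_d\ge8\qquad\text{for all } d\ge2 .
\end{equation}
They form a closed subset of a projective bundle over $\Omega$, whose image in
$\Omega$ is therefore closed. By Lemma \ref{l:algebra} and Remark \ref{r:sums},
this image contains the general point of $\sigma_8$. So our form $f$ has a
hyperplane $J$ satisfying \eqref{e:star}.

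Fix any such $J$, set $B=T/(J)$ and choose $Q\in f_2^\perp\setminus J$. As $f$
is admissible, $B/QB=T/f^\perp$. Hence
\[
\dim B_d\le\dim B_{d-2}+\dim (T/f^\perp)_d ,
\]
with equality exactly when $Q$ is injective on $B_{d-2}$. Starting from
$\dim B_0=1$ and $\dim B_1=7$, we find inductively that the right hand side is
$8$ for all $d\ge2$ and, by \eqref{e:star}, that equality always holds. Thus
$Q$ is not a zero divisor, and $B$ is a Gorenstein ring of dimension $1$ with
the Hilbert function stated in (i).

We claim that $J=J_f$. Write a linear syzygy as $z+v\otimes Q$, with
$z\in V\otimes J$. Then $vQ=0$ in $B$, so $v=0$. This gives $J_f\subset J$.
For the other inclusion, let $t\in V$ be a non-zero divisor of $B$. The ring
$B/tB$ is Gorenstein with Hilbert function $1,6,1$, so its multiplication is a
non-degenerate quadratic form on $\bar V=V/\C t$. Reduction modulo $t$ maps $J$
isomorphically onto the space $\bar J$ of harmonic quadrics, which is an
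irreducible representation of $O(6)$. The smallest subspace
$\bar J'\subset\bar J$ such that $\bar V\otimes\bar J'$ contains all linear
syzygies of $\bar J$ is invariant under $O(6)$. It is not zero, because of the
syzygy $y_3\cdot y_1y_2=y_2\cdot y_1y_3$. Hence $\bar J'=\bar J$. Moreover each
linear syzygy of $\bar J$ lifts to one of $J$: if $\sum v_ig_i=tg$ with
$g_i\in J$, then $g\in J$, since $t$ is not a zero divisor. So $J_f$ maps onto
$\bar J$, and the claim is proved.

This gives (i) and (ii). It also shows that $J_f$ is the only hyperplane
satisfying \eqref{e:star}, which implies (v). Part (iii) holds because $B$ is
Cohen--Macaulay, so that $B_d$ injects into the $8$-dimensional space
$H^0(\OO_{\Gamma_f}(d))$, and because $B/QB$ is Artinian.

As for (iv), the kernel of $f$ on $B_3$ is $QV$, and the regular functions on
$\Gamma_f$ are the quotients $g/Q$ with $g\in B_2$. If the submodule generated
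by $Qv$ lies in the kernel, then $f(gv)=0$ for all $g\in B_2$, whence $v=0$.
\end{proof}

\begin{rem}\label{r:reduced}
By Remark \ref{r:sums} and part (v), if an admissible form $f$ equals
$\sum_{i=1}^8\ell_i^3$, then $\Gamma_f$ consists of the eight distinct points
$[\ell_i]$. Conversely, if $\Gamma_f$ is reduced, then $f$ is a sum of eight
cubes, because it factors through $H^0(\OO_{\Gamma_f}(3))$.
\end{rem}

\begin{cor}\label{c:family}
Over the variety $\sigma_8\cap\Omega$, the spaces $J_f$ and $(T/(J_f))_d$ form
vector bundles, and the schemes $\Gamma_f$ are the fibres of a closed subscheme
of $(\sigma_8\cap\Omega)\times\pp(V)$ which is finite and flat of degree $8$.
\end{cor}

\begin{proof}
The spaces $Z_f$, $J_f$ and $(T/(J_f))_d$ are in turn the kernel, the image and
the cokernel of maps of vector bundles. These maps have constant rank by Lemma
\ref{l:open} and Proposition \ref{p:scheme}, and the base is reduced.
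\end{proof}

\section{On the surface of a Sylvester net.}\label{s:nets}

In this section $N$ is a net whose plane $\Pi=\Pi_N$ lies in
$\sigma_8\cap\Omega$. We denote by $X\subset\Pi\times\pp(V)$ the restriction to
$\Pi$ of the family of Corollary \ref{c:family}, by $\pi\colon X\to\Pi$ the
projection, and by $h$ and $H$ the pull-backs to $X$ of the hyperplane classes
of $\Pi$ and $\pp(V)$.

The surface $X$ is Cohen--Macaulay, being finite and flat over $\Pi$. By Remark
\ref{r:reduced}, it is reduced if and only if $N$ is a Sylvester net, and then
it is the surface $X_N$ of the introduction. So the following statement proves
part (1) of the Structure Theorem.

\begin{prop}\label{p:surface}
In the above setting:
\begin{enumerate}[\rm(i)]
\item $X$ is Gorenstein, $K_X\equiv H-h$, $2K_X\equiv h$ and $3K_X\equiv H$;
\item $\pi_*\OO_X\cong\OO_\Pi\oplus\OO_\Pi(-2)^{\oplus7}$ and
$\pi_*\omega_X\cong\OO_\Pi(-1)^{\oplus7}\oplus\OO_\Pi(-3)$;
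\item $X$ is connected, $K_X$ is ample, $K_X^2=2$ and $p_g=q=0$;
\item $H^0(X,2K_X)=N^*$ and $H^0(X,3K_X)=V$.
\end{enumerate}
\end{prop}

\begin{proof}
Set $\BB_d=\pi_*\OO_X(dH)$. For $d\ge2$ this is the bundle with fibres
$(T/(J_f))_d$, by Proposition \ref{p:scheme}, (iii). The lines $f_2^\perp/J_f$
form a subbundle $\QQ\cong\OO_\Pi(r)$ of $\BB_2$, for some integer $r$. The
induced map $\pi^*\QQ\to\OO_X(2H)$ vanishes nowhere, so
\begin{equation}\label{e:r}
2H\equiv rh .
\end{equation}
The tautological cubic form is a map $T_3\otimes\OO_\Pi\to\OO_\Pi(1)$. By
Proposition \ref{p:scheme}, (i) and (ii), it induces exact sequences
\begin{gather}
0\to\OO_\Pi(r)\to\BB_2\to V^*\otimes\OO_\Pi(1)\to0,\label{e:B2}\\
0\to V\otimes\OO_\Pi(r)\to\BB_3\to\OO_\Pi(1)\to0,\label{e:B3}
\end{gather}
while $\BB_4\cong\BB_2(r)$ by \eqref{e:r}. The degrees of $\BB_2$, $\BB_3$,
$\BB_4$ are thus
\[
r+7,\qquad 7r+1,\qquad 9r+7 .
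\]
Since $\pi$ is finite and flat, $\det\BB_{d+1}\otimes(\det\BB_d)^{-1}$ is the
norm of $\OO_X(H)$, for every $d$. So the three degrees are in arithmetic
progression, and this forces $r=3$.

Set $L=H-h$. By \eqref{e:r} we have $2L\equiv h$ and $3L\equiv H$, hence
$3H\equiv L+4h$. The sequences \eqref{e:B2} and \eqref{e:B3} split, because
line bundles on a plane have no $H^1$. Therefore
\begin{align*}
\pi_*\OO_X&\cong\BB_2(-3)\cong\OO_\Pi\oplus\OO_\Pi(-2)^{\oplus7},\\
\pi_*\OO_X(L)&\cong\BB_3(-4)\cong\OO_\Pi(-1)^{\oplus7}\oplus\OO_\Pi(-3).
\end{align*}
The last map in \eqref{e:B3}, twisted by $\OO_\Pi(-4)$, is a map
\begin{equation}\label{e:trace}
\pi_*\OO_X(L)\to\OO_\Pi(-3)\cong\omega_\Pi .
\end{equation}
By duality for the finite morphism $\pi$, it corresponds to a map
$\OO_X(L)\to\omega_X$. By Proposition \ref{p:scheme}, (iv), the direct image of
this map is injective on each fibre. Both direct images are bundles of rank
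$8$, so $\OO_X(L)\cong\omega_X$. This proves (i) and (ii).

The class $2K_X\equiv h$ is ample and $h^2=8$. The other assertions in (iii)
follow from (ii), which also gives $h^0(2K_X)=3$ and $h^0(3K_X)=7$. Finally
$N^*$ and $V$ inject into these two spaces, the second one because $\Gamma_f$
spans $\pp(V)$.
\end{proof}

\begin{rem}
There is no $3$-dimensional linear space in $\sigma_8\cap\Omega$. For such a
space the same proof would give the same two direct images on $\pp^3$. The
first one gives $\chi(2jL)=\binom{j+3}{3}+7\binom{j+1}{3}$. As $\chi(dL)$ is a
polynomial in $d$, we would get $\chi(L)=7/4$.
\end{rem}

\section{On the net of a numerical Campedelli surface.}\label{s:surfaces}

Let $X$ be a reduced, connected, projective Gorenstein surface such that:
\begin{equation}\label{e:hyp}
\begin{gathered}
K_X \text{ is ample},\qquad K_X^2=2,\qquad p_g=0,\\
H^1(X,mK_X)=0\text{ for all } m\in\Z,\qquad |2K_X|\text{ has no base points}.
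\end{gathered}
\end{equation}
The canonical model of a numerical Campedelli surface with free bicanonical
system satisfies these conditions: the vanishing holds for $m=0,1$ because
$q=0$, and for the other values of $m$ by the Kawamata--Viehweg theorem and
duality.

By Riemann--Roch, $h^0(2K_X)=3$ and $h^0(3K_X)=7$. We take $V=H^0(X,3K_X)$. The
bicanonical map $\pi\colon X\to\pp^2$ is finite and flat of degree $8$. Under
the duality isomorphism
$\pi_*\omega_X\cong\mathcal{H}om(\pi_*\OO_X,\OO_{\pp^2}(-3))$, evaluation at
$1$ is the \emph{trace}
\[
\operatorname{tr}\colon\pi_*\omega_X\to\OO_{\pp^2}(-3).
\]
Its twist by $\OO_{\pp^2}(4)$ gives a linear map
\begin{equation}\label{e:net}
T_3\to H^0(X,9K_X)\to H^0(\pp^2,\OO_{\pp^2}(1)).
\end{equation}
Evaluating at a point $x\in\pp^2$, we obtain a cubic form $f_x$, which depends
linearly on the homogeneous coordinates of $x$. Let $N(X)$ be the space of
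these forms.

\begin{prop}\label{p:net}
If $X$ satisfies \eqref{e:hyp}, then $N(X)$ is a Sylvester net, and the
bicanonical and tricanonical maps give an isomorphism $X\cong X_{N(X)}$.
\end{prop}

\begin{proof}
The sheaf $\OO_{\pp^2}$ is a direct summand of $\pi_*\OO_X$, so the kernel
$\KK$ of the trace is a direct summand of $\pi_*\omega_X$, of rank $7$. By
\eqref{e:hyp}, $H^1(\KK(j))=0$ for all $j$, and $\KK$ is a sum of line bundles
by Horrocks' theorem. Since $h^0(\KK)=0$ and $h^0(\KK(1))=7$, we get
$\KK(1)=V\otimes\OO_{\pp^2}$. In other words, the sequence
\begin{equation}\label{e:V}
0\to V\otimes\OO_{\pp^2}\to\pi_*\OO_X(3K_X)\to\OO_{\pp^2}(-2)\to0
\end{equation}
is exact.

Fix $x\in\pp^2$ and write $\pi^{-1}(x)=\Spec A$. Trivialize $\OO_X(3K_X)$, and
hence $\OO_X(9K_X)$, on $\Spec A$. The twists of the trace by $\OO_{\pp^2}(1)$
and by $\OO_{\pp^2}(4)$ then become functionals $\lambda$ and $\tau$ on $A$.
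Evaluation at $1$ vanishes on no non-zero submodule of $A^*$, so each of
$\lambda$ and $\tau$ generates $A^*$. By \eqref{e:V} the restriction map
identifies $V$ with $\ker\lambda$, and by definition
$f_x(v_1v_2v_3)=\tau(v_1v_2v_3)$.

Lemma \ref{l:algebra} now shows that $f_x$ is admissible, in particular
non-zero, for every $x$. So $N(X)$ is a net, whose plane we identify with
$\pp^2$. The general fibre of $\pi$ is reduced, hence the general $f_x$ is a
sum of eight cubes, and $N(X)$ is a Sylvester net.

By Lemma \ref{l:algebra}, (i), and Proposition \ref{p:scheme}, (v), the
tricanonical map is a morphism which sends each fibre $\pi^{-1}(x)$
isomorphically onto $\Gamma_{f_x}$. Therefore $X\to\pp^2\times\pp(V)$ is a
closed embedding with the same support as $X_{N(X)}$. Both surfaces are
reduced, so they coincide.
\end{proof}

\begin{proof}[Proof of part $(2)$ of the Structure Theorem]
The existence of the net is Proposition \ref{p:net}. If $N$ is any Sylvester
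net, then $X_N$ satisfies \eqref{e:hyp} by Proposition \ref{p:surface}. In the
proof of that proposition the trace of $X_N$ was identified with
\eqref{e:trace}, that is, with the tautological cubic form of $N$. The
isomorphisms of line bundles involved are unique up to scalars, because
$h^0(\OO_{X_N})=1$. Hence $N(X_N)=N$.

Consequently an isomorphism $X_N\to X_{N'}$ induces, through the tricanonical
systems, an element of $\PGL(V)$ which carries $N$ to $N'$. Conversely, such an
element induces an isomorphism $X_N\to X_{N'}$, and the two constructions are
inverse to each other. This gives the uniqueness of the net and the assertion
on automorphisms.
\end{proof}

Let $\MM^\circ$ be the open subset of the moduli space of numerical Campedelli
surfaces where the bicanonical system is free. Let $F(\sigma_8)$ be the variety
of planes contained in $\sigma_8$, with its reduced structure, and let
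$\NN\subset F(\sigma_8)$ be the set of Sylvester nets $N$ such that $X_N$ has
at most Du Val singularities.

\begin{cor}\label{c:moduli}
The set $\NN$ is open in $F(\sigma_8)$. The map $N\mapsto X_N$ is a surjective
morphism $\mu\colon\NN\to\MM^\circ$, whose fibres are the orbits of $\PGL(V)$
and have dimension $48$. It induces a bijection between the irreducible
components of $\NN$ and those of $\MM^\circ$.
\end{cor}

\begin{proof}
The planes contained in $\Omega$ form an open subset of $F(\sigma_8)$. By
Corollary \ref{c:family} it carries a flat family of surfaces, and having at
most Du Val singularities is an open condition. So $\NN$ is open and $\mu$ is a
morphism. Its image and its fibres are given by the Structure Theorem. The
stabilizers are finite, being automorphism groups of surfaces of general type.

The group $\PGL(V)$ is connected, so each component $\NN_i$ of $\NN$ is a union
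of fibres. It remains to show that $\mu(\NN_i)\subset\overline{\mu(\NN_j)}$
implies $i=j$. Take $N\in\NN_i$ on no other component, and a deformation of
$X_N$ over a smooth curve whose general fibre belongs to $\mu(\NN_j)$. By the
vanishing in \eqref{e:hyp}, the spaces in \eqref{e:net} form vector bundles on
this curve near the origin, and the trace commutes with base change. After
trivializing these bundles we obtain a curve in $\NN$ through $N$, whose
general point lies in $\NN_j$. Hence $N\in\NN_j$ and $i=j$.
\end{proof}

\section{Examples of Sylvester nets.}\label{s:ex}

We begin with the classical Campedelli surfaces, whose nets can be written down
at once.

\begin{example}
Index the seven variables $y_i$ by the non-zero elements of $(\Z/2\Z)^3$, and
consider the forms
\begin{equation}\label{e:fano}
f=\sum a_{ijk}\,y_iy_jy_k ,
\end{equation}
where the sum runs over the seven sets $\{i,j,k\}$ with $i+j+k=0$, that is,
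over the lines of the Fano plane. Summing over the eight characters $\chi$, one
has
\[
\sum_\chi\Bigl(\sum_i\chi(i)\,t_iy_i\Bigr)^3=48\sum t_it_jt_k\,y_iy_jy_k .
\]
The incidence matrix of the Fano plane is non-singular, so $f$ is a sum of
eight cubes whenever no $a_{ijk}$ vanishes.

Let now $X$ be a $(\Z/2\Z)^3$-cover of the plane branched on seven general
lines, one for each non-zero element of the group. The covering map is the
bicanonical map, and $H^0(X,3K_X)$ is the sum of the seven non-trivial
characters. The trace is invariant, so $f_x$ has the form \eqref{e:fano}, with
coefficients linear in $x$. By Remark \ref{r:reduced}, the branch lines are the
seven lines $a_{ijk}(x)=0$.
\end{example}

The rest of the section is devoted to the Existence Theorem. Fix an abelian
group $G$ of order $n\le7$. For a homomorphism $\varphi$ of principally
polarized abelian varieties, $\varphi^\vee$ denotes the dual homomorphism.

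\begin{lem}\label{l:curve}
There are a smooth curve $D$ of genus $2$ and two morphisms $p\colon D\to E$
and $p'\colon D\to E'$ of degree $3$ to elliptic curves such that:
\begin{enumerate}[\rm(i)]
\item $(p_*,p'_*)\colon J(D)\to E\times E'$ is an isogeny with kernel
isomorphic to $G$;
\item $p_*p'^*\colon E'\to E$ is not zero.
\end{enumerate}
\end{lem}

\begin{proof}
Let $E$ be an elliptic curve without complex multiplication, and let
$\varphi\colon E\to E'$ be an isogeny with cyclic kernel of order $k=9-n\ge2$.
Then $\Hom(E,E')=\Z\varphi$. The matrix
\[
\begin{pmatrix}3&\varphi^\vee\\ \varphi&3\end{pmatrix}
\]
defines a polarization $M$ on $E\times E'$ with $\chi(M)=9-k=n$. It is not
divisible by any integer greater than $1$, so it has type $(1,n)$ and its
kernel $K(M)$ is isomorphic to $(\Z/n\Z)^2$.

Choose a subgroup $\Lambda\cong G$ of $K(M)$. It is maximal isotropic, since it
is either cyclic of order $n$ or the $2$-torsion of $(\Z/4\Z)^2$. The group
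$K(M)$ meets $E$ in $E[3]\cap\ker\varphi$, which has order $1$ or $3$, and
similarly for $E'$. If $3$ divides $n$, then $K(M)$ has four subgroups of order
$3$. So in all cases we can arrange that $\Lambda$ meets $E$ and $E'$
trivially. Then $M$ descends to a principal polarization on
$J=(E\times E')/\Lambda$, and $E$ and $E'$ embed in $J$.

Suppose that $J$ is a polarized product $E_1\times E_2$, and let $(u_1,u_2)$
and $(u'_1,u'_2)$ be the two embeddings. Then
\[
\deg u_1+\deg u_2=\deg u'_1+\deg u'_2=3,\qquad
\varphi=(u'_1)^\vee u_1+(u'_2)^\vee u_2 .
\]
None of the four maps is zero, for otherwise one of the embeddings would have a
kernel of order $3$. So the two summands of $\varphi$ have degrees $1$ and $4$,
or $2$ and $2$. Each summand is a multiple of $\varphi$. The first case
contradicts $k\ge2$. In the second case each summand is $\pm\varphi$, and their
sum cannot be $\varphi$.

Hence, by Weil's theorem, $J$ is the Jacobian of a smooth curve $D$ of genus
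$2$. The duals of the two embeddings restrict to morphisms $p$ and $p'$ on $D$,
with $p_*p^*=3$, $p'_*p'^*=3$ and $p_*p'^*=\varphi^\vee$. The isogeny
$(p_*,p'_*)$ is dual to $E\times E'\to J$, so its kernel is the dual group of
$\Lambda$.
\end{proof}

Set $\EE=\ker(p_*\omega_D\to\omega_E)$. It is a direct summand of
$p_*\omega_D$, of rank $2$ and degree $1$. Let $Y=\pp(\EE)$ and let $C$ be its
tautological class. By the structure theorem for triple covers (see
\cite{Mir, CE}), $D$ embeds in $Y$, over $E$, as the zero divisor of a section
of $\OO_Y(3C)\otimes\det\EE^{-1}$. Hence $K_Y+D\equiv C$, $C^2=1$ and $D^2=3$.

Let $\alpha\in H^0(\omega_D)$ be the pull-back of a non-zero form on $E$, and
let $\beta\in H^0(\omega_D)$ be a non-zero form whose trace to $E$ vanishes.

\begin{lem}\label{l:Y}
With the above notation:
\begin{enumerate}[\rm(i)]
\item $\pi_1(D)\to\pi_1(Y)=\pi_1(E)$ is surjective;
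\item $C$ is ample and $|2C|$ has no base points;
\item $H^i(Y,\T_Y(-D))=0$ for $i=0,1$, and $h^2(Y,\T_Y(-D))=1$;
\item the map $H^1(D,\T_D)\to H^2(Y,\T_Y(-D))$ given by the sequence
\[
0\to\T_Y(-D)\to\T_Y(-\log D)\to\T_D\to0
\]
is, up to a non-zero scalar, the pairing with
$\alpha\beta\in H^0(\omega_D^{\otimes2})$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $p$ has prime degree and is ramified, so it factors through no
non-trivial \'etale cover of $E$. This gives (i), and shows that $p^*$ is
injective on $\Pic^0(E)$.

Hence $h^1(p_*\omega_D\otimes\eta)=h^1(\omega_E\otimes\eta)$ for all
$\eta\in\Pic^0(E)$, that is, $H^1(\EE\otimes\eta)=0$. So $\EE$ has no summand
of degree $\le0$, and it is indecomposable. By \cite{At}, $Y$ is the symmetric
square $E^{(2)}$, and $C$ is the ample curve $\{e+x: x\in E\}$ for some
$e\in E$. The class $2C$ is the pull-back of a line under the morphism
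$E^{(2)}\to(\pp^1)^{(2)}=\pp^2$ induced by $|2e|$. This proves (ii).

In the sequence
\[
0\to\T_{Y/E}(-D)\to\T_Y(-D)\to\OO_Y(-D)\to0
\]
the first term has degree $-1$ on the fibres of $Y\to E$, so it has no
cohomology. Moreover $H^i(\OO_Y(-D))$ is dual to
$H^{2-i}(\OO_Y(C))=H^{2-i}(\EE)$. This gives (iii), and shows that the dual
space $H^0(\Omega^1_Y(K_Y+D))$ of $H^2(\T_Y(-D))$ is spanned by the product of
a $1$-form from $E$ with a section of $K_Y+D$. The residue of this section is a
non-zero multiple of $\beta$. The transpose of the map in (iv) is the
restriction $H^0(\Omega^1_Y(K_Y+D))\to H^0(\omega_D^{\otimes 2})$, so (iv)
follows.
\end{proof}

Let $Y'$, $C'$, $\alpha'$, $\beta'$ be obtained from $p'$ in the same way, and
let
\[
X_0=Y\cup_DY'
\]
be the normal crossing surface obtained by identifying the two copies of $D$.

\begin{lem}\label{l:X0}
The surface $X_0$ has the following properties:
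\begin{enumerate}[\rm(i)]
\item $K_{X_0}$ is ample, $K_{X_0}^2=2$, $\chi(\OO_{X_0})=1$ and
$\pi_1(X_0)\cong G$;
\item $|2K_{X_0}|$ has no base points and $H^1(X_0,2K_{X_0})=0$;
\item the Kuranishi space of $X_0$ is smooth of dimension $6$, and its tangent
space maps onto $H^0(\T^1)$, where
$\T^1=\mathcal{E}xt^1(\Omega^1_{X_0},\OO_{X_0})$.
\end{enumerate}
\end{lem}

\begin{proof}
The class $K_{X_0}$ restricts to $C$ and to $C'$, and
$\chi(\OO_{X_0})=\chi(\OO_Y)+\chi(\OO_{Y'})-\chi(\OO_D)=1$. By van Kampen's
theorem and Lemma \ref{l:Y}, (i), the group $\pi_1(X_0)$ is a quotient of
$\pi_1(E)$, hence it is abelian. It is therefore the cokernel of
$H_1(D,\Z)\to H_1(E,\Z)\oplus H_1(E',\Z)$, which is isomorphic to $G$ by Lemma
\ref{l:curve}, (i).

In the sequence
\[
0\to\OO_Y(2C-D)\oplus\OO_{Y'}(2C'-D)\to\OO_{X_0}(2K_{X_0})\to
\omega_D^{\otimes2}\to0
\]
the two summands on the left have degree $-1$ on the fibres of the rulings, so
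they have no cohomology. Thus $H^1(X_0,2K_{X_0})=0$, and each of
$H^0(X_0,2K_{X_0})$, $H^0(Y,2C)$ and $H^0(Y',2C')$ restricts isomorphically
onto $H^0(\omega_D^{\otimes2})$. Part (ii) now follows from Lemma \ref{l:Y},
(ii).

The sheaf $\T_{X_0}$ of derivations of $X_0$ fits into the sequence
\[
0\to\T_Y(-D)\oplus\T_{Y'}(-D)\to\T_{X_0}\to\T_D\to0 .
\]
By Lemma \ref{l:Y}, (iii) and (iv), we obtain an exact sequence
\[
0\to H^1(\T_{X_0})\to H^1(\T_D)
\xrightarrow{\ (\alpha\beta,\ \alpha'\beta')\ }\C^2\to H^2(\T_{X_0})\to0 .
\]
The form $\alpha'$ is not proportional to $\alpha$, by Lemma \ref{l:curve},
(i). It is not proportional to $\beta$ either, because its trace to $E$ is
non-zero by Lemma \ref{l:curve}, (ii). On a curve of genus $2$ one has
$H^0(\omega_D^{\otimes2})=\operatorname{Sym}^2H^0(\omega_D)$, so $\alpha\beta$
and $\alpha'\beta'$ are linearly independent. Hence $h^1(\T_{X_0})=1$ and
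$H^2(\T_{X_0})=0$.

The sheaf $\T^1$ is the product of the normal bundles of $D$ in $Y$ and in $Y'$
(see \cite{Fr}). It has degree $6$, so $h^0(\T^1)=5$ and $H^1(\T^1)=0$. As
$X_0$ is a reduced local complete intersection, its first order deformations
and their obstructions lie in $\Ext^1(\Omega^1_{X_0},\OO_{X_0})$ and
$\Ext^2(\Omega^1_{X_0},\OO_{X_0})$. By the local-to-global spectral sequence,
the second space is zero and the first one is an extension of $H^0(\T^1)$ by
$H^1(\T_{X_0})$. This proves (iii).
\end{proof}

\begin{proof}[Proof of the Existence Theorem]
The line bundle $\T^1$ is very ample on $D$, so it has a section $s$ with six
simple zeros. By Lemma \ref{l:X0}, (iii), there is a deformation
$\mathcal X=\{X_t\}$ of $X_0$ over a disc which induces $s$. Near a point of
$D$ it has an equation
\[
xy=t\,g(z,t),
\]
where $g(z,0)$ is a local expression of $s$. At each point either $g$ or
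$\partial g/\partial z$ is non-zero. So, after shrinking the disc, $X_t$ is
smooth for $t\ne0$, and the only singularities of $\mathcal X$ are six ordinary
double points, at the zeros of $s$.

Blowing up the divisor $Y$ gives a small resolution of $\mathcal X$. The new
family is semistable. Its central fibre is the union along $D$ of $Y$ and $Y'$,
one of which has been blown up at the six zeros of $s$. Therefore $X_t$ is
obtained by removing a tubular neighbourhood of $D$ from each of the two
components and gluing the boundaries by an isomorphism of circle bundles (see
\cite{Pe}). Let $\gamma$ be a fibre of this circle bundle. By van Kampen's
theorem, the quotient of $\pi_1(X_t)$ by the normal closure of $\gamma$ is
\[
\pi_1(Y)*_{\pi_1(D)}\pi_1(Y')=\pi_1(X_0)\cong G .
\]
Each of the six exceptional curves is a sphere meeting $D$ transversally at one
point, so $\gamma$ bounds a disc in $X_t$. Hence $\pi_1(X_t)\cong G$.

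By Lemma \ref{l:X0}, (i), for small $t\neq0$ the surface $X_t$ has ample
canonical class, $K^2=2$ and $\chi=1$. Its fundamental group is finite, so
$q=0$, and $X_t$ is a numerical Campedelli surface. By Lemma \ref{l:X0}, (ii),
the bicanonical sections of $X_0$ extend to $\mathcal X$, so $|2K_{X_t}|$ has
no base points.

By openness of versality and Lemma \ref{l:X0}, (iii), the Kuranishi space of
$X_t$ is smooth of dimension at most $6$. Its dimension is at least
$10\chi-2K^2=6$. So $X_t$ lies on a unique component of the moduli space, which
has dimension $6$. The general member of this component has ample canonical
class, free bicanonical system and fundamental group $G$. It is of the form
$X_N$ by the Structure Theorem.
\end{proof}

Taking $G$ trivial and applying Corollary \ref{c:moduli}, we obtain an
algebraic description of a complete family of simply connected surfaces.

\begin{cor}
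The variety of planes contained in $\sigma_8$ has an irreducible component of
dimension $54$ such that, for its general point $N$, the surface $X_N$ is a
smooth, simply connected numerical Campedelli surface. These surfaces are dense
in an irreducible component of the moduli space.
\qed
\end{cor}

\end{document}
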